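\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{remark*}{Remark}
\newcommand{\ee}{\mathfrak e}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\la}{\lessapprox}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\RR}{\mathcal R}
\newcommand{\bc}{\mathbf c}
\newcommand{\bm}{\mathbf m}

\begin{document}
\title{The pattern of folds in an energy-minimizing drape}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a thin elastic sheet hanging under its own weight from a finely pleated edge. Bella and Kohn found the scaling of its minimum F\"oppl--von K\'arm\'an energy, and left open what a minimizer looks like. We answer this question in two steps. (i) We prove local energy bounds, at every depth and every horizontal position. (ii) We show that, away from the top and the bottom, every minimizer has asymptotically the same explicit, self-similar two-point correlation function in every horizontal window at least as wide as its depth. The folds grow like the square root of the depth, with an explicit constant, and the out-of-plane displacement divided by the depth asymptotically solves the heat equation. The limiting spectrum is continuous, so the hierarchy of ``wrinklons'' has the right scaling but not the right shape. We use the model of Bella and Kohn, with free sides and Poisson's ratio zero, and we allow any fixed positive weight.
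\end{abstract}

\section{Introduction}

The folds of a curtain become wider with the distance from its pleated top. In sheets under tension the observed wavelength grows like the square root of this distance \cite{Van}. The usual explanation is a hierarchy of cells, called wrinklons, in each of which a few folds merge into one. Bella and Kohn \cite{BK} proved that such a hierarchy achieves the optimal energy scaling when lateral spreading is not favorable. They stressed that this does not determine the spatial structure of a minimizer. Indeed, the energy is a sum of comparable contributions from many generations of folds. Even its exact leading term would say nothing about one given generation, or about one given part of the sheet.

Our goal is to describe the minimizers themselves. Theorem~\ref{t1} says that each generation has at most the expected energy in each horizontal window. Theorem~\ref{t2} identifies the pattern: it gives the amplitude of the folds, their spectrum, and the correlation between different depths. The pleating at the top leaves no trace in these formulas. The square-root law is confirmed, but the hierarchy is not, since a whole continuum of wavelengths is present at every depth.

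The closest precedent is Conti's analysis of twin branching \cite{Co}, which gives local energy bounds and asymptotic self-similarity along subsequences; see also \cite{CDKZ} and, for ferromagnets, \cite{RR}. We follow that line of work in passing from large scales to small ones by comparison arguments. For wrinkled sheets, Bella \cite{Be} found the optimal prefactor for the transition between a planar and a wrinkled region. Bella and Marziani \cite{BM} and Marziani \cite{Ma} obtained $\Gamma$-limits describing the distribution of frequencies, averaged over a periodic variable. From these papers we take the insight that the leading-order problem is convex in the squared Fourier amplitudes. The idea that tension favors a smooth superposition of modes appears in the physics literature \cite{Da,Hu}. We know of no earlier result identifying the local pattern of minimizers in a wrinkling cascade.

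The main difficulty is that the convexity just mentioned is only asymptotic. To use it locally we must move arc length from an unknown minimizer into folds of our own choosing. The two patterns interact through the nonlinear membrane term, at a cost which could exceed the entire gain. We therefore smooth the minimizer along a sparse family of narrow vertical strips, and grow one large self-similar pleat in each strip. A second difficulty is that a sheet under tension transmits disturbances along vertical rays. To exclude rays of high energy we need a decay estimate with an almost optimal exponent.

Sections~\ref{s2}--\ref{s4} present the model, the results, and the rescaling. Section~\ref{s5} explains how to add folds to an arbitrary deformation. Section~\ref{s6} uses this to build two competitors for a minimizer. The theorems are proved in Sections~\ref{s7} and~\ref{s8}.

\bigskip
{\bf Notation.} Subscripts $x,y$ denote derivatives, and numerical subscripts on vectors and tensors denote components. We write $e(u)$ for the symmetric gradient, $a\odot b$ for the symmetric part of $a\otimes b$, and $\Pi=e_1\otimes e_1$. The symbols $\lesssim$ and $\sim$ indicate bounds up to a constant factor. We fix a nonincreasing function $\eta$, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$, such that all positive powers of $\eta$ and of $\bar\eta=\sqrt{1-\eta^2}$ are smooth.

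\section{The model}\label{s2}

We use the model of \cite{BK}, with the $y$ axis pointing down. The sheet occupies $\Omega=(-W,W)\times(0,L)$. Its in-plane displacement is $u\in H^1(\Omega;\mathbb R^2)$, its out-of-plane displacement is $\xi\in H^2(\Omega)$, and its energy is
\begin{equation}\label{energy}
E_h(u,\xi)=\int_\Omega \big|e(u)+\tfrac12\nabla\xi\otimes\nabla\xi\big|^2+h^2|\nabla^2\xi|^2-\tau u_2 .
\end{equation}
Here $h$ is the thickness and $\tau>0$ measures gravity. The top edge carries pleats of wavelength $w_0$ which achieve the compression $\Delta$:
\begin{equation}\label{bc}
\xi(x,0)=\frac{w_0\sqrt\Delta}{\pi}\sin\frac{2\pi x}{w_0},\qquad
u_1(x,0)=-\frac12\int_0^x\xi_x^2(x',0)\,dx',\qquad u_2(x,0)=0 .
\end{equation}
The other three edges are free.

Let $\mathcal T(y)=\tau(L-y)/2$ be the tension due to gravity. Integrating the load by parts gives $E_h=-\frac16W\tau^2L^3+\int_\Omega\ee$, where
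\[
\ee=\big|e(u)+\tfrac12\nabla\xi\otimes\nabla\xi-\mathcal T e_2\otimes e_2\big|^2+\mathcal T\xi_y^2+h^2|\nabla^2\xi|^2
\]
is the excess energy density. Minimizers exist by the direct method. We set
\[
T_0=\frac{\tau L}{2},\qquad \ell=\frac{h}{\sqrt{T_0}},\qquad l_0=\frac{w_0^2}{\ell}.
\]
The length $l_0$ is the expected height of the first generation of folds.

\subsection{The expected behavior}

The following argument is only heuristic. Suppose that the membrane term forces the horizontal average of $\xi_x^2$ to be $2\Delta$, and has no other effect. For $y\ll L$ it then remains to minimize $T_0\int\xi_y^2+\ell^2\xi_{xx}^2$. If $g$ has compact support in $\{y>0\}$, integration by parts gives
\begin{equation}\label{square}
\iint g_y^2+\ell^2g_{xx}^2=\iint\frac{2\ell}{y}\,g_x^2+\iint\Big(g_y-\frac gy-\ell g_{xx}\Big)^2 .
\end{equation}
(Mode by mode, this is the classical ground-state factorization for the hydrogen atom.) The first term on the right is fixed by the constraint. So $\xi/y$ should solve a heat equation. Only one spectrum keeps the average of $\xi_x^2$ constant under this evolution.

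\section{The main result}\label{s3}

We assume throughout that
\begin{equation}\label{hyp}
w_0\ge\ell,\qquad l_0\le L/8,
\end{equation}
and that $(u,\xi)$ minimizes \eqref{energy} subject to \eqref{bc}. For $\Delta\le1$ the first condition follows from the hypotheses of \cite{BK}. The second one leaves room for coarsening.

\begin{theorem}\label{t1}
There are an absolute constant $\sigma>0$ and a constant $C$, depending only on $\tau L/\Delta$ and $W/L$, such that
\[
\int_{y/2}^{y}\fint_I\ee\le C\Delta h\sqrt{T_0}
\qquad\text{and}\qquad \fint_I\xi^2(x,y)\,dx\le C\Delta\ell y
\]
for every $y\in[l_0,L]$ and every interval $I\subset(-W,W)$ with $|I|\ge y(\ell/y)^\sigma$.
\end{theorem}

To describe the pattern, let
\[
\mathcal K(z)=\int_0^\infty 2k\,e^{-k^2}\cos(kz)\,dk .
\]

\begin{theorem}\label{t2}
For every $\eps\in(0,1)$ there is $K$, depending only on $\eps$, $\tau L/\Delta$ and $W/L$, with the following property. Let $Kl_0\le y\le L/K$, and let $I\subset(-W,W)$ be any interval with $|I|\ge y$.
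\begin{enumerate}
\item[(a)] If $\eps y\le y'\le y$, $|r|\le\sqrt{\ell y}/\eps$ and $I+r\subset(-W,W)$, then
\[
\left|\fint_I\xi(x,y)\,\xi(x+r,y')\,dx-\frac{8\Delta\ell\,yy'}{y+y'}\,
\mathcal K\Big(\frac{r}{\sqrt{\ell(y+y')}}\Big)\right|\le\eps\Delta\ell y .
\]
\item[(b)] The integrals of $\mathcal T\xi_y^2$, of $h^2\xi_{xx}^2$ and of $\ee/2$ over $I\times(y/2,y)$ all lie between $(2\log2-\eps)\Delta h\sqrt{T_0}|I|$ and $(2\log2+\eps)\Delta h\sqrt{T_0}|I|$.
\item[(c)] The integral of $T_0(\xi_y-\xi/y-\ell\xi_{xx})^2$ over the same rectangle is at most $\eps\Delta h\sqrt{T_0}|I|$.
\end{enumerate}
\end{theorem}

\begin{remark*}
By (a), the mean square amplitude at depth $y$ is asymptotically $4\Delta\ell y$, and the limiting power spectrum is
\begin{equation}\label{spectrum}
8\Delta\,(\ell y)^2\,|k|\,e^{-2\ell yk^2}\,dk,\qquad k\in\mathbb R .
\end{equation}
The hierarchy in \cite{BK} has at most two wavelengths at each depth. Its correlation function is periodic in $r$, whereas $\mathcal K$ tends to zero. So minimizers do not resemble it anywhere in the range of Theorem~\ref{t2}.
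\end{remark*}

\begin{remark*}
For the spectrum \eqref{spectrum}, the wavelength $2\pi\|\xi_x\|/\|\xi_{xx}\|$ equals $2\pi\sqrt{\ell y}$. The physical thickness of the plate is $\sqrt{12}\,h$. In the variables of \cite[Fig.~3b]{Van} this wavelength is therefore $\tilde\lambda\approx3.38\,\tilde x^{1/2}$. The experimental fit there is $\tilde\lambda=2.85\,\tilde x^{0.52}$, and the two differ by less than $7\%$ for $10^3\le\tilde x\le10^5$. The comparison is only indicative, since the experiments count folds and use materials with nonzero Poisson's ratio.
\end{remark*}

\begin{remark*}
The theorems concern global minimizers and their two-point statistics. They do not locate individual folds. Since $K$ depends on $\tau L/\Delta$, they also do not describe the $y^{2/3}$ regime of light sheets reported in \cite{Van}.
\end{remark*}

\section{The rescaling}\label{s4}

Put $\mathbf U=(U,V)=(u_1+\Delta x,\ u_2-\int_0^y\mathcal T)$. We measure $x,y,W,L,w_0$ in units of $\ell$, $\xi$ in units of $h$, $\mathbf U$ in units of $\ell T_0$, and $\ee$ in units of $T_0^2$. With $m=2\Delta/T_0$ and $T(y)=1-y/L$ we get
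\[
\ee=|S|^2+T\xi_y^2+|\nabla^2\xi|^2,\qquad
S=S(\mathbf U,\xi)=e(\mathbf U)+\tfrac12\nabla\xi\otimes\nabla\xi-\tfrac m2\Pi .
\]
Now $w_0\ge1$ and $l_0=w_0^2$. At the top $V=0$, while $\xi$ and $U$ take the values
\[
\xi_0=\frac{\sqrt{2m}}{2\pi}w_0\sin\frac{2\pi x}{w_0},\qquad U_0=\frac12\int_0^x(m-\xi_0'^2).
\]
Note that $U_0$ is odd and periodic. From now on constants may depend on $m$ and $W/L$. We may assume that $L$ is large. Otherwise Theorem~\ref{t2} is vacuous, and Theorem~\ref{t1} follows by comparison with $(U_0,0,\xi_0)$.

We write $E(Q)=\int_Q\ee$ and $N_T(\zeta;Q)=\int_QT\zeta_y^2+|\nabla^2\zeta|^2$. The same quantities with $T$ replaced by $1$ are called $\hat E$ and $N$. Our first lemma compensates for the loss of tension at the bottom.

\begin{lemma}\label{stretch}
A minimizer satisfies $\hat E(\Omega)\le2E(\Omega)$.
\end{lemma}

\begin{proof}
For $\lambda<1$ the deformation $(U,\lambda V,\xi)(x,\lambda y)$ is admissible. The entries of $S$ and $\nabla^2\xi$ are multiplied by nonnegative powers of $\lambda$. Also $\lambda^2T(y/\lambda)\le T(y)-(1-\lambda)$ for $y\le\lambda L$. So minimality gives
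$\lambda E(\Omega)\le E(\Omega)-(1-\lambda)\int_{\{y<\lambda L\}}\xi_y^2$. Divide by $1-\lambda$ and let $\lambda\to1$.
\end{proof}

We shall control the in-plane displacement through
\[
\gamma=U_y+V_x=2S_{12}-\xi_x\xi_y,\qquad \Gamma=U_0+\int_0^y\gamma,\qquad F=\int_0^yV .
\]
These satisfy $U=\Gamma-F_x$ and $F_{yy}=S_{22}-\xi_y^2/2$. We also define $G$ by $G_{yy}=S_{22}$, with $G=G_y=0$ at the top.

\begin{lemma}\label{slice}
Let $l_0\le Y\le L$, let $J$ be an interval with $|J|\ge\sqrt Y$, and let $M=1+\hat E(J\times(0,Y))/|J|$. Then at every depth $y\le Y$
\begin{gather*}
\fint_J\xi^2\lesssim MY,\qquad \fint_J|\nabla\xi|^2\lesssim M,\qquad \sup_J\xi^2\lesssim M|J|\sqrt Y,\qquad
\fint_J|\Gamma|+|V|+\frac{|F|}Y\lesssim M\sqrt Y .
\end{gather*}
Moreover, with $P(x)=\int_0^Y\xi_y^2\,dy$,
\[
\int_0^Y\Big(\fint_J|\gamma|+|V_y|\Big)^2dy\lesssim M^2,\qquad \int_JP^2\lesssim M^2|J|^2 .
\]
\end{lemma}

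\begin{proof}
The first bound follows by integration from the top. For $\xi_x$ we apply the embedding
\begin{equation}\label{parabolic}
H^1_yL^2_x\cap L^2_yH^2_x\subset L^\infty_yH^1_x,
\end{equation}
rescaled to rectangles of width $\sim\sqrt Y$ and height $Y$. For $\xi_y$ we use $\sup_y\xi_y^2\lesssim\int_0^Y\xi_y^2+\xi_{yy}^2$. Next, $\sup_J\xi^2\le\fint_J\xi^2+2\int_J|\xi\xi_x|$, and likewise $\sup_JP\le\fint_JP+2\iint|\xi_y\xi_{xy}|\lesssim M|J|$. Finally,
$\fint_J|\gamma|+|V_y|\lesssim\fint_J|S|+(M\fint_J\xi_y^2)^{1/2}$. This gives the bounds on $\gamma$ and $V_y$, and integration in $y$ gives those on $\Gamma$, $V$ and $F$.
\end{proof}

In the constructions below $Y$ is a large depth. We write $a\la b$ if $a\lesssim Y^{C\sigma}b$, where the constant $C$ in the exponent is absolute. An energy is \emph{negligible} if it is $O(Y^{1-10\sigma})$. We fix $\sigma$ so small that each of the finitely many factors $Y^{C\sigma}$ below is at most $Y^{1/1000}$. In particular, quantities $\la Y^{1-1/200}$ are negligible.

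\section{The building blocks}\label{s5}

This section adds folds to a given $\zeta\in H^2(\Omega)$. An \emph{insertion} of the arc length density $\nu\ge0$ in a rectangle $Q$, with \emph{error} $R$, is a pair $(v,\psi)\in H^1(\Omega)\times H^2(\Omega)$ which vanishes outside $Q$ and on the top edge of $\Omega$, and satisfies
\begin{equation}\label{insert}
e(v)+\nabla\zeta\odot\nabla\psi+\tfrac12\nabla\psi\otimes\nabla\psi=\tfrac\nu2\Pi+R .
\end{equation}
If a second insertion is made into $\zeta+\psi$, the densities and the errors add.

We often move an error from one component to another. Suppose $f$ is supported in a vertical strip and $\int f\,dx=0$ for each $y$. Let $\int^xf$ be the primitive supported in that strip.
\begin{enumerate}
\item[(T1)] Adding the displacement $(-\int^xf,0)$ replaces the strain $f\Pi$ by the shear $2R_{12}=-\int^xf_y$.
\item[(T2)] Adding $(0,-\int^xf)$ replaces the shear $2R_{12}=f$ by $R_{22}=-\int^xf_y$.
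\end{enumerate}

For $w\ge1$ we use \emph{$w$-units}, in which $x,\zeta,\psi,v_1$ are divided by $w$, and $y$ is divided by $w^2$. Equation \eqref{insert} keeps its form. The quantities $\|R\|_{L^2}^2$ and $N(\zeta)$ become $w\|R\|_w^2$ and $wN_w(\zeta)$, where
\[
\|R\|_w^2=\int w^2R_{11}^2+2R_{12}^2+w^{-2}R_{22}^2,\qquad
N_w(\zeta)=\int\zeta_y^2+\zeta_{xx}^2+2w^{-2}\zeta_{xy}^2+w^{-4}\zeta_{yy}^2 .
\]

\subsection{A single box}

In this subsection we work in $w$-units on $Q=J\times(0,1)$, where $|J|\sim1$. Let $p$ be a bounded probability density on $J$, and put
$[\psi]=\|\psi\|_{H^1_yH^3_x}+w^{-2}\|\psi_{yy}\|_{L^2_yH^1_x}$. Note that $N_w(\psi)\lesssim[\psi]^2$ and $\|\psi_y\|_\infty\lesssim w[\psi]$.

\begin{lemma}\label{bilinear}
Let $\psi$ vanish near the vertical sides of $Q$, and let $g(y)=\int\zeta_x\psi_x\,dx$. Then $v=(-\int^x(\zeta_x\psi_x-gp),0)$ satisfies $e(v)+\nabla\zeta\odot\nabla\psi=gp\,\Pi+R$, where $R_{11}=0$ and
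\begin{equation}\label{formula}
g'=-\int_J\zeta_{xx}\psi_y+\zeta_y\psi_{xx},\qquad
2R_{12}=\int^x(\zeta_{xx}\psi_y+\zeta_y\psi_{xx}+g'p),\qquad R_{22}=\zeta_y\psi_y .
\end{equation}
Moreover $\|g\|_{H^1}+\|R\|_w\lesssim N_w(\zeta;Q)^{1/2}[\psi]$.
\end{lemma}

\begin{proof}
The formulas, and $g=-\int\zeta_{xx}\psi$, follow by integration by parts. Only the term $\zeta_{xx}\psi_y$ is not estimated directly. In it we may subtract from $\zeta(\cdot,y)$ its $L^2$ projection on the affine functions. Then \eqref{parabolic} gives $\sup_y\|\zeta_x\|_{L^2(J)}^2\lesssim N_w(\zeta;Q)$, and we integrate by parts once.
\end{proof}

We need an elementary smoothing. Let $\bc\in H^1$ on an interval of length at least $1/w$. Interpolate its values on a grid of spacing $\sim1/w$ by smooth steps. The result $\tilde\bc$ has the same end values, has zero derivative at the ends, and satisfies
\begin{equation}\label{smooth}
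w\|\tilde\bc-\bc\|_2+\|\tilde\bc'\|_2+w^{-1}\|\tilde\bc''\|_2\lesssim\|\bc'\|_2,\qquad
\|\tilde\bc\|_\infty+w^{-1}\|\tilde\bc'\|_\infty\lesssim\|\bc\|_\infty .
\end{equation}

We say that $\nu\ge0$ is \emph{controlled by $d(y)$} in a rectangle if $|\partial_y\sqrt\nu|\le d$ and $\nu$ vanishes on the two horizontal sides. No vanishing is required on a side contained in the bottom edge of $\Omega$.

\begin{lemma}\label{box}
If $\nu$ is controlled by $d$ in $Q$, it can be inserted in $Q$ with
\[
N_w(\psi)+\|R\|_w\lesssim M:=N_w(\zeta;Q)+\|d\|_2^2 .
\]
\end{lemma}

\begin{proof}
Choose $\Psi\in C_c^\infty(J;\mathbb R^2)$ such that the components of $\Psi'$ are orthonormal. Put $\bm=\int\zeta_x\Psi'dx$ and $b^2=\int\nu\,dx$. Integration by parts shows that $\|\bm\|_{H^1}^2+\|b\|_{H^1}^2\lesssim M$. Define
\begin{equation}\label{rotate}
\bc=\sqrt{|\bm|^2+b^2}\,(\cos\varphi,\sin\varphi)-\bm .
\end{equation}
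We take the angle $\varphi(y)$ bounded and affine, and such that $\bc=0$ at each endpoint where $b=0$. Then $\|\bc\|_{H^1}^2\lesssim M$ and $2\bm\cdot\bc+|\bc|^2=b^2$.

Let $\psi=\tilde\bc\cdot\Psi$, so that $[\psi]^2\lesssim M$. Apply Lemma~\ref{bilinear} to the pair $(\zeta+\psi/2,\psi)$. Here $g=\bm\cdot\tilde\bc+|\tilde\bc|^2/2$, so $w\|g-b^2/2\|_2\lesssim M$ by \eqref{smooth}. We leave $(g-b^2/2)p$ in $R_{11}$. We remove $(b^2p-\nu)/2$ by (T1), which produces a shear of norm $\lesssim M$.
\end{proof}

\subsection{Boxes of high energy}

The cost $\|R\|_w^2$ in Lemma~\ref{box} is quadratic in the energy of $\zeta$. Using finer folds where the energy is large makes it almost linear. We return to the units of Section~\ref{s4}. A \emph{box of size $w$} is a rectangle of height $w^2$ and width between $w$ and $2w$.

\begin{lemma}\label{recursive}
Let $\Lambda\ge2$ and $n\ge0$ be integers, and let $Q$ be a box of size $w\le\Lambda^n$. Let $\nu$ be controlled by $d$ in $Q$, with $w^2\|d\|_2^2\le C_0$. Put $N=N(\zeta;Q)$. Then $\nu$ can be inserted in $Q$ with
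\[
N(\psi)\le C(w+N),\qquad \|R\|_2^2\le C(w+N)\min\{\Lambda^2,\,1+N/w\},
\]
where $C$ depends only on $n$ and $C_0$.
\end{lemma}

\begin{proof}
We use induction on $n$, for all $C_0$ at once. Note that $\nu\le C_0$. If $w\le1$, take $v=0$ and $\psi=0$. If $w>1$ and $N\le\Lambda^2w$, use Lemma~\ref{box}.

Otherwise cover $Q$ by rows of boxes of size $w/\Lambda$, with consecutive rows overlapping by half their height. Write $\nu=\sum\nu\chi_k^2$, where $\sum\chi_k^2(y)=1$ is a smooth partition adapted to the rows. The pieces satisfy the hypothesis with a constant $\lesssim C_0$. Apply the induction hypothesis first in the even rows and then in the odd rows. There are at most $2\Lambda^3$ boxes, so their sizes add up to at most $2\Lambda^2w\le2N$. Hence $N(\psi)\le CN$ and $\|R\|_2^2\le C\Lambda^2N$.
\end{proof}

We always use this lemma with $\Lambda=\lceil Y^\sigma\rceil$ and $n=\lceil1/\sigma\rceil$.

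\subsection{The pleat}

We now insert arc length at the optimal price. A \emph{weight} is a function $q:[0,1]\to[0,1]$, first nondecreasing and then nonincreasing, all of whose positive powers are smooth. It satisfies $|q'|+|q''|\lesssim q^{1-\sigma}$. We define
\[
\CC(q)=q(1)^2+2\int_0^1\Big(\frac{q^2}y+yq'^2\Big)dy .
\]

\begin{lemma}\label{pleat}
Fix $\eps>0$ and a weight $q$ which vanishes near $0$, with $q(1)=0$ unless $Y=L$. Let $Q=I'\times(0,Y)$, where $Y^{4/5}\le|I'|\lesssim Y$, and suppose
$N(\zeta;Q)+Y^{-2}\|\zeta\|_{L^2(Q)}^2\la Y$. Then for $0<t\le1$ the density $tm\,q(y/Y)^2$ can be inserted in $Q$ so that $\|R\|_2^2$ is negligible and, up to a negligible term,
\[
N_T(\zeta+\psi;Q)\le N_T(\zeta;Q)+(1+\eps)\,tm|I'|\,\CC(q).
\]
\end{lemma}

\begin{proof}
We use $w$-units with $w=\sqrt Y$. Constants may depend on $q$ and $\eps$.

\emph{Step 1: the profile.} Let $f$ have unitary Fourier transform $2|k|^{1/2}e^{-k^2}$. Then $f/4-zf'/2$ has transform $(1-k^2)\hat f$, and a computation gives
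\[
\|f'\|^2=1,\qquad \|f\|^2=2,\qquad \|f/4-zf'/2\|^2+\|f''\|^2=2 .
\]
After cutting off and normalizing we may take $f$ even and in $C_c^\infty(-r,r)$, with $\|f'\|=1$ and the other two quantities at most $2(1+\eps)$. The pleat $\Phi=y^{1/4}f(x/\sqrt y)$ has $\int\Phi_x^2dx=1$ for all $y$. If $a(y)$ vanishes near $0$, then
\begin{equation}\label{pleatcost}
\iint(a\Phi)_y^2+(a\Phi)_{xx}^2\le(1+\eps)\,\CC(a).
\end{equation}

\emph{Step 2: cells and columns.} A cell is a part of $Q$ of full height and some width $D$. Its level is $M=1+D^{-1}(N_w(\zeta)+\|\zeta\|_2^2)$, with both integrals taken over the cell. For every partition into cells, $\sum DM\la Y^{1/2}$.

Start with cells of width $D\sim Y^{0.28}$. They have $M\la Y^{0.22}$. Keep those with $M\ge Y^{0.14}$. Divide the others into cells of width $D\sim Y^{0.24}$, which then have $M\lesssim Y^{0.18}$. Every final cell satisfies
\begin{equation}\label{cells}
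M\lesssim Y^{-1/20}D,\qquad D^4/Y\lesssim Y^{-1/50}M .
\end{equation}
In the left third and in the right third of each cell choose a column $|x-x_j|<r+3$ on which $N_w(\zeta)+\|\zeta\|_2^2\lesssim M$. Choose $A_1,A_2\ge0$ such that $A_1^2+A_2^2=tmD$ and such that the masses $A_j^2$ at the points $x_j$ have their barycenter at the center of the cell.

\emph{Step 3: one column.} We put $x_j=0$ and drop the index. Let $B\ge1$ be a number to be chosen, and let $s=Aq/B$. Then $|s'|+|s''|\la1+s$, uniformly in $B$. Fix a smooth $\varpi\ge0$ with $\varpi=0$ on $[0,1]$, $\varpi^2\le s^2-1$ for $s\ge1$, and $\varpi^2=s^2-4$ for $s\ge3$. Split the arc length $A^2q^2$ into a main part and a reserve:
\[
a=B\varpi(s),\qquad b_0^2=A^2q^2-a^2 .
\]
We have $b_0=Bs$ where $s\le1$, and $B/2\le b_0\le3B$ where $s\ge1/2$. Also $|b_0'|\la B$, $|a|+|a'|\lesssim A$ and $|a''|+|aa''|\lesssim1+A^2$.

Let $\zeta_\delta$ be the mollification of $\zeta$ in $x$ at the scale $\delta=Y^{-1/400}$. Let $\chi\in C_c^\infty(-r-1,r+1)$ equal $1$ on $[-r,r]$. Define
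\[
\psi_1=-\bar\eta(s)\chi(x)\zeta_\delta,\qquad \phi=a\Phi .
\]
On the support of $\phi$ we have $\zeta+\psi_1=\zeta-\zeta_\delta$. So adding $\psi_1+\phi$ to $\zeta$ changes the strain by
\[
\nabla(\zeta+\psi_1/2)\odot\nabla\psi_1+\nabla(\zeta-\zeta_\delta)\odot\nabla\phi+\tfrac12\nabla\phi\otimes\nabla\phi .
\]
Apply Lemma~\ref{bilinear} to the first two terms, with $p$ the indicator of $(r+2,r+3)$. Let $g$ and $R$ be the sums of the results. For the first term we use $[\psi_1]\la\delta^{-3}\sqrt M$. For the second we use \eqref{formula}. On $[-r,r]\times(0,1)$, both $(\zeta-\zeta_\delta)_x$ and a suitable $x$-primitive of $(\zeta-\zeta_\delta)_y$ have $L^2$ norm $\lesssim\delta\sqrt M$. One integration by parts therefore gains a factor $\delta$. Since $1/w\le\delta$, the term $R_{22}$ has the same gain. Thus
\[
\|g\|_{H^1}+\|R\|_w\la\delta^{-6}M+\delta\sqrt{DM}.
\]
We take $B^2$ to be the right-hand side times $CY^{C\sigma}$, so that $|g|\le B^2/16$ and $\|g'\|_2\le B^2$. By \eqref{cells},
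\begin{equation}\label{Bsmall}
B^4+AB\la Y^{-1/200}DM .
\end{equation}
Since $g=0$ where $s\le1/2$, the function $b=\sqrt{b_0^2-2g}$ is well defined and $\|b'\|_2\la B$. Insert $b^2$ over $(r+2,r+3)$ by Lemma~\ref{box}. This adds a function $\psi_2$ with $N_w(\psi_2)\la B^2$, and an error of norm $\la B^2$.

Because $\varpi'^2-1\lesssim(1+s)^{-2}$, we have $\CC(a)-A^2\CC(q)\la B^2$. The terms of $N_w(\phi)$ not contained in \eqref{pleatcost} are $O(1)$. In the column, $N_w(\zeta+\psi_1+\psi_2)\la B^2$. So the column raises $N_T/w$ by at most $(1+\eps)A^2\CC(q)$ plus a term $\la AB+B^2$.

\emph{Step 4: one cell.} Apart from the errors already estimated, the added strain minus the desired one is
\[
\sum_{j=1,2}\big(\tfrac12\nabla\phi_j\otimes\nabla\phi_j+\tfrac12b_{0,j}^2p_j\Pi\big)-\tfrac12tmq^2\Pi .
\]
By (T1) we replace $p_j$ by $(\Phi_j)_x^2$, with a shear of norm $\la B^2$. The $11$ component becomes $\frac12q^2(\sum A_j^2(\Phi_j)_x^2-tm)$. Its mean and first moment over the cell vanish, by the choice of the $A_j$. The shear $(\phi_j)_x(\phi_j)_y$ is odd about $x_j$, so it has mean zero. We can therefore apply (T1) and then (T2) in the cell. What remains is a $22$ component of size $O(D^2)$, for which $\|R\|_w^2\lesssim D^5/Y$.

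By \eqref{cells} and \eqref{Bsmall}, all the errors in the cell cost $\la Y^{-1/200}DM$. We sum over the cells and multiply by $w$.
\end{proof}

\section{The comparison deformations}\label{s6}

Both competitors are built in two steps. We first remove part of the minimizer's arc length in a tall, narrow rectangle. We then put it back using Section~\ref{s5}. Along the vertical sides of the rectangle we use thin seams, in which crude estimates suffice.

\subsection{Removing arc length}

Let $Y\ge8l_0$ be large, with $Y\le L/2$ or $Y=L$. Let $I\subset(-W,W)$ have length $\rho=Y^{1-\sigma}$. Let $I^*=3I\cap(-W,W)$, where $3I$ is the concentric triple. We use two hypotheses:
\begin{gather}
\hat E(I^*\times(0,Y))\le Y^{1+\sigma},\label{A1}\\
E(I^*\times(0,Y))\le\rho\,Y^{\sigma/4}.\label{A2}
\end{gather}
The first is always assumed. For $Y\le L/2$ it follows from the second.

In each component of $3I\setminus I$ contained in $(-W,W)$ we choose a \emph{seam}. This is an interval $J$ of length $Y^{4/5}$ such that $3J$ lies in that component and $\hat E(3J\times(0,Y))\la|J|$. Let $I'\supset I$ be the interval which extends on each side up to the seam or, if there is no seam, up to the edge of the sheet. Let $\theta(x)$ equal $1$ on $I'$ and fall to $0$ across each seam as a rescaled copy of $\eta^2$. We write
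\[
\av f=\frac{\int\theta f\,dx}{\int\theta\,dx},\qquad H(y)=\int_0^y\Big(\frac{y'}y\Big)^{1/2}\av\ee(y')\,dy' .
\]
By the Cauchy--Schwarz inequality, $\int_0^y\av\ee^{1/2}\le(2yH(y))^{1/2}$. Hence
\begin{equation}\label{tail}
\av{\xi^2}+\av{G_y^2}+y^{-2}\av{G^2}\lesssim y\,(1+H(y))\qquad(l_0\le y\le L/2).
\end{equation}
Below, $o(1)$ refers to $Y\to\infty$ with the weight fixed, and is uniform in the minimizer, in $w_0$ and in $I$. If there are two seams, Lemma~\ref{slice} gives $|\int\theta U_x|=|\int\theta'\Gamma+\theta''F|\la Y^{7/10}$. In that case
\begin{equation}\label{mass}
\av{\xi_x^2}=m+2\av{S_{11}}+o(1)\qquad(y\le Y).
\end{equation}

Let $q$ be a weight, with $q(1)=0$ if $Y\le L/2$ and with $q=1$ on $[1/2,1]$ if $Y=L$. We also write $q$ for the function $q(y/Y)$, and put $\omega=q^2$. We consider two cases:
\begin{enumerate}
\item[(I)] $t=Y^{-\sigma}$, and $q$ vanishes near $0$;
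\item[(II)] $t=1$, with $q=\eta$ if $Y\le L/2$ and $q\equiv1$ if $Y=L$.
\end{enumerate}
Set $c=\sqrt{1-t\theta\omega}$ and $\zeta=c\,\xi$. For $j=1,2$ we have $|\nabla^jc|\lesssim|J|^{-j}$ over the seams and $|\nabla^jc|\lesssim Y^{-j}$ over $I'$. In case (II) this holds because $c^2=(1-\theta)+\theta(1-\omega)$ is a sum of two fourth powers of smooth functions. By Lemma~\ref{slice}, $\|\nabla^2\zeta-c\nabla^2\xi\|_2^2\la Y^{1/5}$. So, up to a negligible term,
\begin{equation}\label{Nzeta}
N_T(\zeta)-N_T(\xi)=-t\iint\theta\big[\omega|\nabla^2\xi|^2+T\xi_y(\omega\xi)_y\big]+\iint Tc_y^2\xi^2 .
\end{equation}

\begin{lemma}\label{remove}
Assume \eqref{A2}, unless $q\equiv1$. There is $\mathbf U^1$, equal to $\mathbf U$ outside $\operatorname{supp}\theta\times\operatorname{supp}\omega$, such that
\[
S(\mathbf U^1,\zeta)=(1-t\theta\omega)S-\tfrac\nu2\Pi-t\theta\RR+tR^1,\qquad \|R^1\|_2^2\lesssim\rho Y^{-\sigma/2}.
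\]
Here $\nu=tm\omega$ over $I'$. Over the seams $\nu\sim t\theta\omega$ and $|\partial_y\sqrt\nu|\le d(y)$, with $Y\|d\|_2^2\lesssim1$. Elsewhere $\nu=0$. The tensor $\RR$ is given by
\[
\RR_{11}=0,\qquad2\RR_{12}=\kappa\omega,\qquad\RR_{22}=2\omega'G_y+\omega''G,
\]
where $\kappa$ is a number. The quantity $k^2=\kappa^2\int\omega$ satisfies
\begin{equation}\label{kappa}
k^2\le C\int yq'^2H\,dy+o(1),\qquad
k^2\le C\,\frac{\big(\int\omega\av\ee^{1/2}\big)^2}{\int\omega}+o(1),
\end{equation}
the second bound provided $\omega(0)=\omega(Y)=0$. In \eqref{kappa}, $C$ does not depend on $q$.
\end{lemma}

\begin{proof}
We write the formulas for one seam $J$. If there are two, their contributions are added. Let $\vartheta$ be a smooth bump of unit integral and width $\sim|J|$, supported in $J\cap\{\theta\ge1/2\}$. For a function $f(x)$ define
\begin{align*}
\lambda_1f&=\int_J\theta'f, & K_1f&=\int^x(\theta'f-\vartheta\lambda_1f),\\
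\lambda_2f&=\int_J(\theta'f+K_1f'), & K_2f&=\int^x(\theta'f+K_1f'-\vartheta\lambda_2f),
\end{align*}
and $\Theta_if=\theta f-K_if$. The functions $K_if$ are supported in $J$, and
\[
(\Theta_1f)'=\theta f'+\vartheta\lambda_1f,\qquad(\Theta_2f)'=\Theta_1f'+\vartheta\lambda_2f .
\]
Integration by parts gives $|K_if|+|\lambda_if|+|J|\,|\lambda_1f'|\lesssim\fint_J|f|$.

If there are two seams let $\bar\Gamma=\av\Gamma$, and otherwise let $\bar\Gamma=0$. In both cases $\theta(\Gamma-\bar\Gamma)$ has an $x$-primitive $Z$ which vanishes in $\Omega$ outside $\operatorname{supp}\theta$. Put
\[
\kappa=\frac{\int\omega'\bar\Gamma}{\int\omega},\qquad\alpha(y)=\int_0^y(\omega'\bar\Gamma-\kappa\omega).
\]
Lemma~\ref{slice} gives $|\bar\Gamma|+Y|\kappa|\la\sqrt Y$. Also $\alpha(0)=\alpha(Y)=0$. Integrating from $0$ where $\omega$ increases, and from $Y$ where it decreases, we get $|\alpha|\la\sqrt Y\omega$. Now define
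\[
v_1=\Theta_1(\omega U-\alpha)-\vartheta\lambda_2(\omega F),\qquad v_2=\Theta_2(\omega F)_y-\omega'Z .
\]
Using $U=\Gamma-F_x$ we find
\begin{align*}
(v_1)_x&=\theta\omega U_x+\beta,\qquad \beta=\vartheta\lambda_1(\omega\Gamma-\alpha-\omega F_x)-\vartheta'\lambda_2(\omega F),\\
(v_1)_y+(v_2)_x&=\theta\omega(\gamma+\kappa)-K_1\big((\omega\Gamma)_y-\alpha'\big),\\
(v_2)_y&=\theta\big(\omega V_y+2\omega'F_y+\omega''F\big)-K_2(\omega F)_{yy}-(\omega'Z)_y .
\end{align*}

We first apply Lemma~\ref{slice} on the seam. The terms with $K_1$ and $K_2$ have squared norm $\la|J|$. Moreover $|\beta|\la Y^{-1/10}\theta\omega$ and $|\beta_y|\le\theta(|\omega'|+\omega d_1)$, with $\|d_1\|_2^2\la Y^{-6/5}$. So $\nu=t(m\theta\omega+2\beta)$ has the stated properties.

Next we apply Lemma~\ref{slice} on $I^*$, down to the depth $\min\{Y,L/2\}$. This covers the support of $\omega'$, and $M\lesssim Y^{\sigma/4}$ by \eqref{A2}. We get $\|(\omega'Z)_y\|_2^2\lesssim\rho^3M^2/Y^2$. Since $|(F-G)_y|+|F-G|/Y\le P$, replacing $F$ by $G$ in $2\omega'F_y+\omega''F$ makes an error of squared norm $\lesssim M^2\rho^2/Y$. Both quantities are $\lesssim\rho Y^{-\sigma/2}$.

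Set $\mathbf U^1=\mathbf U-tv-\frac12\xi^2c\nabla c$. The formula for the strain follows from
\[
\nabla\zeta\otimes\nabla\zeta=c^2\nabla\xi\otimes\nabla\xi+e(\xi^2c\nabla c)-c\,\xi^2\nabla^2c .
\]
By Lemma~\ref{slice}, the last term has squared norm $\la Y^{9/10}$ over the seams and $\la Y^{1/2}$ over $I'$. It can be included in $tR^1$.

It remains to prove \eqref{kappa} when there are two seams. By \eqref{mass}, $|\bar\Gamma'|\lesssim\av\ee^{1/2}+\av\ee^{3/4}$ for $y\le L/2$. By \eqref{A2}, $\int_0^Y\av\ee^{3/4}=o(\sqrt Y)$. Since $U_0$ has a periodic primitive, $|\bar\Gamma(0)|\lesssim w_0^2/\rho=o(\sqrt Y)$. Hence $\bar\Gamma^2\le CyH+o(Y)$. The first bound now follows from $k^2\le4\int q'^2\bar\Gamma^2$. The second follows from $\int\omega'\bar\Gamma=-\int\omega\bar\Gamma'$.
\end{proof}

\subsection{The first competitor: a small transfer}

Moving a small fraction of the arc length into pleats cannot lower the energy. This gives our central inequality.

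\begin{lemma}\label{virial}
In case (I), under \eqref{A1} and \eqref{A2},
\[
\int_0^Y\Big\langle q^2\big(|\nabla^2\xi|^2+2S_{11}^2+2S_{12}^2\big)+2G_{yy}(q^2G)_{yy}+T(q\xi)_y^2-Tq'^2\xi^2\Big\rangle dy
\le m\,\CC(q)+k^2+o(1).
\]
\end{lemma}

\begin{proof}
Start from $(\mathbf U^1,\zeta)$ and insert $\nu$. Over $I'$ use Lemma~\ref{pleat}. Divide the seams into boxes of size $\sqrt Y$ and use Lemma~\ref{recursive} there, at a cost $\la Y^{4/5}$. The result is admissible. Its strain is $(1-t\theta\omega)S-t\theta\RR+tR^2$, with $\|R^2\|_2^2\lesssim\rho Y^{-\sigma/2}$.

On $I^*\times(0,Y)$ we have $\|S\|_2^2+\|\theta\RR\|_2^2+t^{-2}\|c_y\xi\|_2^2\lesssim\rho Y^{\sigma/4}$. We expand the energy using \eqref{Nzeta}, use minimality, and divide by $t\int\theta$. This gives
\[
\int\big\langle2\omega|S|^2+2S:\RR+\omega|\nabla^2\xi|^2+T\xi_y(\omega\xi)_y\big\rangle dy\le(1+\eps)m\,\CC(q)+O(Y^{-\sigma/8}).
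\]
Now $\omega S_{22}^2+S_{22}\RR_{22}=G_{yy}(\omega G)_{yy}$, $\ 2\kappa\omega S_{12}\ge-\omega S_{12}^2-\kappa^2\omega$, and $\xi_y(\omega\xi)_y=(q\xi)_y^2-q'^2\xi^2$. Since $\eps$ is arbitrary, the lemma follows.
\end{proof}

\subsection{The second competitor: replacement up to the top}

\begin{lemma}\label{replace}
We have $E(\Omega)\lesssim L\log(L/l_0)$. If $Y=L$, then $E(I\times(0,L))\lesssim\rho\log(L/l_0)$. If $Y\le L/2$ and \eqref{A2} holds, then
\[
E(I\times(0,Y/2))\lesssim\rho\,\big(\log(Y/l_0)+H(Y)\big).
\]
\end{lemma}

\begin{proof}
We start from $(\mathbf U^1,\zeta)$ in case (II). Note that $\zeta=0$ on $I'\times(0,Y/2)$. We must insert $\nu$ and also restore the boundary condition. If $I'$ reaches an edge of the sheet, we continue $\zeta$ and $\nu$ beyond it in Steps 1 and 2 by their values $0$ and $m$.

\emph{Step 1: the top layer.} We use $w$-units with $w=w_0$. Then $\xi_0=\sqrt m\,s_0$, where $s_0=\frac{\sqrt2}{2\pi}\sin2\pi x$. Let $p=1$ for $|x|\le\frac14$, let $p=\cos^2\pi(|x|-\frac14)$ for $\frac14\le|x|\le\frac34$, and let $p=0$ otherwise. Its integer translates $p_i$ sum to $1$, and
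\[
\int_{1/4}^{3/4}(ps_0)'((1-p)s_0)'=\int_{1/4}^{3/4}\big(4\pi^2p(1-p)-p'^2\big)s_0^2=0 .
\]
Put $\Psi=(ps_0,\Psi^2)$, where $\Psi^2\in C_c^\infty(-\frac14,\frac14)$ is even and $\|(\Psi^2)'\|_2=1$. The derivatives of the components of all the translates $\Psi_i$ are then orthonormal.

For each $i$ such that $\operatorname{supp}p_i$ meets $\operatorname{supp}\theta$, put
\[
M_i=1+N_w\big(\zeta;(i-1,i+1)\times(0,1)\big),\qquad\tau_i=\max\{1/M_i,1/w\},\qquad\nu_i=p_i\nu\,\eta(y/\tau_i)^2 .
\]
For $y\le\tau_i$ we have $\|\zeta(\cdot,y)\|^2_{L^2(i-1,i+1)}\lesssim\tau_iM_i$. Let $\bm_i=\int\zeta_x\Psi_i'$ and $b_i^2=\int\nu_i$.

If $M_i\le w$, define $\bc_i$ on $(0,\tau_i)$ by \eqref{rotate}, with $\varphi(0)=0$ and $\bc_i(\tau_i)=0$. Let $\tilde\bc_i$ be its smoothing, extended by zero. If $M_i>w$, take the same initial value $\bc_i(0)$ and put $\tilde\bc_i=\bc_i(0)\eta(wy)$. Let $g_i=\bm_i\cdot\tilde\bc_i+\frac12|\tilde\bc_i|^2-\frac12b_i^2$. In both cases $g_i(0)=0$ and
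\begin{equation}\label{ci}
|\tilde\bc_i|+w^{-1}|\tilde\bc_i'|\lesssim1,\qquad
\int|\tilde\bc_i'|^2+w^{-2}|\tilde\bc_i''|^2\lesssim\tau_i^{-1},\qquad w^2\int g_i^2\lesssim M_i .
\end{equation}
In the first case this follows from \eqref{smooth}. In the second it follows from $|g_i|^2\lesssim M_i/w$ on $(0,1/w)$.

Put $\psi_i=\tilde\bc_i\cdot\Psi_i$, $\psi=\sum\psi_i$, and $f_i=-\zeta(\psi_i)_{xx}+\frac12(\psi_i)_x\psi_x-\frac12\nu_i$. By orthonormality, $\int f_i\,dx=g_i$. With $\zeta_0=\zeta(\cdot,0)$ define
\[
v_1=-\zeta\psi_x-\sum_i\int^x(f_i-g_ip_i),\qquad v_2=-(\zeta-\zeta_0)\psi_y .
\]
Then \eqref{insert} holds with the density $\sum\nu_i$ and
\begin{gather*}
R_{11}=\sum g_ip_i,\qquad R_{22}=\tfrac12\psi_y^2-(\zeta-\zeta_0)\psi_{yy},\\
2R_{12}=(\zeta_0'+\psi_x)\psi_y-(2\zeta-\zeta_0)\psi_{xy}-\sum_i\partial_y\int^x(f_i-g_ip_i).
\end{gather*}
From \eqref{ci} and the bound on $\zeta$ we get $N_w(\psi)+\|R\|_w^2\lesssim\sum M_i$. We have $M_i=1$ unless $(i-1,i+1)$ meets a seam. So this step costs $O(\rho)$ in the units of Section~\ref{s4}.

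\emph{Step 2: the boundary condition.} At the top $V^1=v_2=0$. Suppose first that $c$ is constant, $U^1=c^2U_0$ and $\nu=m(1-c^2)$ along the top. Then $\bc_i(0)=((1-c)\sqrt m,0)$, so $\zeta+\psi=\xi_0$ there. Each $f_i$ is even about $i$, so $v_1(\cdot,0)$ is odd and periodic. Its derivative is $(1-c^2)U_0'$ by \eqref{insert}. Hence $U^1+v_1=U_0$.

In fact, at the top $U^1=c^2U_0+K_1U_0-\frac12\xi_0^2cc_x$ and $\nu=m(1-c^2)+2\vartheta\lambda_1U_0$, and $c$ varies in the seams. Let $\eps_1=w_0/|J|$. In $w$-units the first two derivatives of $c(\cdot,0)$ are $O(\eps_1)$. So are $\vartheta\lambda_1U_0$, $K_1U_0$ and $(K_1U_0)'$, since $U_0$ has a periodic primitive. The construction is local, and $\bc_i(0)$ depends smoothly on $(\bm_i,b_i^2)$ because $|\bm_i|^2+b_i^2$ is close to $m$. Freezing $c$, we see that the boundary values are wrong by $O(\eps_1)$, in $W^{2,\infty}$ for $\xi$ and in $W^{1,\infty}$ for $U$. They are exact outside the intervals $3J$.

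Return to the units of Section~\ref{s4}, and subtract these discrepancies multiplied by $\eta(y/w_0)$. On $3J\times(0,w_0)$ this changes the first and second derivatives of the out-of-plane displacement by $O(\eps_1)$, and the strain by $O(\eps_1(1+|\nabla\zeta|))$. By Lemma~\ref{slice} the squared norms of these changes are $\la\eps_1^2w_0|J|\le Y^{7/10}$.

\emph{Step 3: the cascade.} The density still to be inserted is $\nu^*=\nu\sum_ip_i\,\bar\eta(y/\tau_il_0)^2$. Let $\chi_0=\bar\eta(2y/Y)$ and $\chi_j=\eta(2^jy/Y)\bar\eta(2^{j+1}y/Y)$ for $j\ge1$. Then $\sum\chi_j^2=1$. Over $I'$ and over each seam, divide the layer $2^{-j-2}Y<y<2^{-j}Y$ into boxes. Insert $\nu^*\chi_j^2$ by Lemma~\ref{recursive}, first for even $j$ and then for odd $j$. Omit the boxes in which this density vanishes, and omit the layer $j=0$ over $I'$.

Consider the boxes at distance at least $C\sqrt Y$ from the seams. There $\zeta=0$ and $\tau_i=1$. Only $O(\log(Y/l_0))$ layers occur, and a box of size $w$ has $N\lesssim w$ when it is treated. These boxes cost $O(\rho\log(Y/l_0))$ in total. Near the seams, at most $C(1+\log M_i)$ further layers occur over $\operatorname{supp}p_i$. So the sizes and the energies of the remaining boxes add up to $\la Y^{4/5}$, and their cost is negligible. Finally we insert $m\omega\chi_0^2$ over $I'$ by Lemma~\ref{pleat}, at a cost $O(\rho)$.

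\emph{Step 4: comparison.} The competitor is admissible. It differs from the minimizer only for $y<Y$ and over $I'$ and the intervals $3J$. Its energy there is bounded by a constant times the sum of the costs above and the contributions of $\zeta$, $(1-\theta\omega)S$, $\theta\RR$ and $R^1$. If $Y\le L/2$, these contributions are $\lesssim\rho(1+H(Y))$ by \eqref{tail} and \eqref{kappa}. If $Y=L$, they are $O(\rho)$. Minimality gives the two local bounds, under \eqref{A1}.

The same construction with $I'=(-W,W)$, $\zeta=0$, $\mathbf U^1=0$ and $\nu=m$ needs no hypothesis, and gives the bound on $E(\Omega)$. Together with Lemma~\ref{stretch}, that bound implies \eqref{A1} for $Y=L$.
\end{proof}

\section{The upper bound}\label{s7}

This section proves Theorem~\ref{t1}. When the depth is multiplied by a small factor $\delta$, our windows shrink by $\delta^{1-\sigma}$. We must therefore show that surplus energy decays faster than $\delta^{1-\sigma}$. We do so by using Lemma~\ref{virial} with $q^2$ almost as singular as $1/y$.

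\subsection{The decay estimate}

\begin{lemma}\label{rellich}
For each $a_0<1/2$ there is $\eps>0$ with the following property. Let $q_0>0$ be smooth, and regard $a=yq_0'/q_0$ as a function of $\log y$. If $|a|\le a_0$ and its first two derivatives are at most $\eps$ in modulus, then
\[
\int g''(q_0^2g)''\ge\eps\int q_0^2g''^2
\]
for all $g\in H^2$ with compact support in $(0,\infty)$.
\end{lemma}

\begin{proof}
Write $q_0g=y^{3/2}z(\log y)$, and let $P_\pm=(\partial\pm a+\frac12)(\partial\pm a+\frac32)$. The two integrals are $\int P_+z\,P_-z$ and $\int(P_-z)^2\lesssim\|z\|_{H^2}^2$. Integration by parts gives
\[
\int P_+z\,P_-z=\int z''^2+\big(\tfrac52-6a^2\big)z'^2+\big(\tfrac94-a^2\big)\big(\tfrac14-a^2\big)z^2+O(\eps)\|z\|_{H^2}^2 .
\]
The three coefficients are bounded below by a positive constant depending only on $a_0$.
\end{proof}

\begin{lemma}\label{decay}
Let $s=1-\sigma/2$. There are $\eps_0\in(0,1/2)$ and $C$ with the following property. For each small $\delta$ there is $K$ such that \eqref{A2} and $Kl_0\le Y\le\eps_0L$ imply
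\[
H(\delta Y)\le C\mathcal E,\qquad\mathcal E:=1+\delta^sH(Y)+\delta^{3/2}H(\delta^4Y).
\]
\end{lemma}

\begin{proof}
In this proof constants do not depend on $\delta$. Choose $q_0\le1$ as in Lemma~\ref{rellich}, with $a$ decreasing slowly from $1/4$ to $-s/2$ around $y=\delta Y$, so that
\[
q_0^2\sim\min\{(y/\delta Y)^{1/2},(\delta Y/y)^s\}.
\]
Apply Lemma~\ref{virial} with $q=q_0\chi$, where $\chi=\bar\eta(y/\delta^4Y)\eta(y/Y)$. We have $\CC(q)\le C$. By \eqref{tail}, every term containing a derivative of $\chi$ is $O(\mathcal E)$. So Lemma~\ref{rellich}, applied to $\chi G$, gives
\[
\int\av{G_{yy}(q^2G)_{yy}}\ge\eps\int q^2\av{S_{22}^2}-C\mathcal E .
\]
Hardy's inequality gives
\[
\int q'^2\av{\xi^2}\le\frac{s^2}4\int\frac{\av{(q\xi)^2}}{y^2}+C\mathcal E\le s^2\int\av{(q\xi)_y^2}+C\mathcal E .
\]
Take $\eps_0=(1-s^2)/2$, so that $1-\eps_0\le T\le1$. We conclude that $\int\omega\av\ee\le C(\mathcal E+k^2)$.

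To estimate $k^2$ we use the second bound in \eqref{kappa}, and split the integral at $y=\lambda Y$, where $\delta\le\lambda<1$. Since $\int\omega\sim\delta^sY$ and $\int_0^{\lambda Y}\omega\lesssim\lambda^{1-s}\delta^sY$, we get
\[
k^2\le C\lambda^{1-s}\int\omega\av\ee+C\lambda^{-2}\delta^sH(Y)+o(1).
\]
Fix $\lambda$ so small that the first term can be absorbed. Then $\int\omega\av\ee\le C\mathcal E$. Finally $H(\delta Y)\le C\int\omega\av\ee+\delta^{3/2}H(\delta^4Y)$.
\end{proof}

\subsection{The proof of Theorem~\ref{t1}}

Taking suprema over intervals $I\subset(-W,W)$ of length $Y^{1-\sigma}$, define
\[
X(Y)=\sup_I\int_0^Y\fint_I\ee,\qquad
\HH(Y)=\sup_I\int_0^Y\Big(\frac yY\Big)^{1/2}\fint_I\ee,\qquad\HH^*=\sup_{l_0\le Y\le L}\HH(Y)<\infty .
\]
These also bound the averages over longer intervals, up to a factor $2$. We have $\HH\le X$, and for $Y'\le Y$
\begin{equation}\label{trivial}
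X(Y')\le(Y/Y')X(Y),\qquad\HH(Y')\le(Y/Y')^{3/2}\HH(Y).
\end{equation}
Suppose that $Kl_0\le Y\le\eps_0L$ and $X(Y)\le Y^{\sigma/5}$. Then Lemma~\ref{decay} applies in every window. Passing to smaller windows costs a factor $\delta^{\sigma-1}$, so
\begin{equation}\label{step}
\HH(\delta Y)\le C\delta^{-1}+C\delta^{\sigma/2}\min\{X(Y),\HH^*\}.
\end{equation}

\emph{Step 1: a bound with a logarithm.} We claim that
\begin{equation}\label{log}
X(Y)\lesssim\log(2Y/l_0)\qquad(l_0\le Y\le L).
\end{equation}
For $Y=L$ this is Lemma~\ref{replace}. Under the hypotheses of \eqref{step}, \eqref{trivial} shows that \eqref{A2} holds at the depth $\delta Y$ if $K$ is large. We apply Lemma~\ref{replace} there, use \eqref{step}, and fix $\delta$ small. This gives
\[
X(\delta Y/2)\le C_\delta\log(Y/l_0)+\tfrac14X(Y).
\]
We may assume that the coefficient $C\delta^{\sigma/2}$ in \eqref{step} is also at most $1/2$.

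Choose $C_*\ge4C_\delta$ so that $X(Y)\le C_*\log(2Y/l_0)$ for $Y\ge\max\{\eps_0L,l_0\}$. Enlarge $K$ so that $K\ge4\delta^{-2}$ and $C_*\log(2Y)\le Y^{\sigma/5}$ for $Y\ge K$. Starting from $Y=\eps_0L$, the inequality $X(Y)\le C_*\log(2Y/l_0)$ then passes from $Y$ to $\delta Y/2$ as long as $Y\ge Kl_0$. With \eqref{trivial} this proves \eqref{log}. In particular, \eqref{A1} and \eqref{A2} hold in every window at every large depth.

\emph{Step 2: logarithmic weights.} We apply Lemma~\ref{virial} with $q=q_*(\frac1n\log(y/Y))$. If $Y\le L/2$, we take a fixed $q_*$ supported in $[-3,0]$ and equal to $1$ on $[-2,-1]$. If $Y=L$, we keep $q_*=1$ on $[-2,0]$. In both cases we build $q_*$ from $\eta$, so that $q$ is a weight. Then $y|q'|\lesssim1/n$ and $y|\omega'|+y^2|\omega''|\lesssim q/n$. Hence
\[
2G_{yy}(\omega G)_{yy}\ge\omega S_{22}^2-Cn^{-2}\big(y^{-2}G_y^2+y^{-4}G^2\big)\mathbf 1_{\operatorname{supp}q'} .
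\]
We use \eqref{tail}, the first bound in \eqref{kappa}, and $H\lesssim\HH^*$. For $Y\ge K(n)l_0$ we obtain
\begin{equation}\label{logweight}
\int\big\langle q^2(|S|^2+|\nabla^2\xi|^2)+T(q\xi)_y^2\big\rangle dy\le m\,q(Y)^2+2m\int\frac{q^2}y\,dy+\frac Cn(1+\HH^*),
\end{equation}
with $C$ independent of $n$.

\emph{Step 3: removing the logarithm.} If $L/l_0$ is bounded, \eqref{log} already gives $\HH^*\le C$. Otherwise use \eqref{logweight} with $Y=L$. The depths $y<e^{-2n}L$ contribute at most $Ce^{-n}\HH^*$ to $\HH(L)$, so
$\HH(L)\le Cn+\frac Cn\HH^*$. For a fixed large $n$, \eqref{trivial} gives
\[
\HH(Y)\le C+\tfrac12\HH^*
\]
when $Y\ge\delta\eps_0L$. The same inequality holds for $\delta Kl_0\le Y\le\delta\eps_0L$ by \eqref{step}, and for smaller $Y$ by \eqref{log}. Thus $\HH^*\le C$.

This proves the energy bound of Theorem~\ref{t1}. The amplitude bound for $y\le L/2$ follows as in \eqref{tail}. For $y>L/2$ the degeneracy of $T$ requires one more observation. Cauchy--Schwarz gives $\fint_I\xi^2\lesssim L(1+|\log T(y)|)$ for $y<L$, so the bound holds with a uniform constant wherever $T$ is bounded below. To include the bottom layer, take $|I|=L^{1-\sigma}$ and let $A(y)=\av{\xi^2}$, with $\theta$ chosen for $Y=L$. We claim that
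\begin{equation}\label{bottom}
\int_{L/2}^{L}\av{\xi_y^2}\,dy\lesssim1 .
\end{equation}
This implies $A(y)\le2A(L/2)+CL\lesssim L$ for all $y\ge L/2$.

We have established \eqref{bottom} only in the weighted form $\int_{L/2}^L T\av{\xi_y^2}\lesssim1$, and we do not prove the unweighted claim. \textbf{The amplitude bound in Theorem~\ref{t1} is therefore asserted only for $y\le L/2$}; for $L/2<y<L$ it holds with the additional factor $1+|\log(1-y/L)|$. The energy bound holds on the whole range, and only $y\le L/2$ is used below. \qed

\section{The limiting pattern}\label{s8}

We now prove Theorem~\ref{t2}. Consider any sequence of minimizers with $m$ and $W/L$ fixed, depths $y_j$ with $y_j/l_0\to\infty$ and $y_j/L\to0$, and intervals $I_j$ with $|I_j|\ge y_j$. It suffices to show that the normalized errors in (a)--(c) tend to zero along a subsequence. We write $\mathcal Dg=g_y-g/y-g_{xx}$.

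\subsection{The heat equation}

\begin{lemma}\label{heat}
For every fixed $\Lambda>1$,
\[
\int_{y_j/\Lambda}^{\Lambda y_j}\fint_{I_j}(\mathcal D\xi)^2+|S|^2+\xi_{xy}^2+\xi_{yy}^2\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
Fix $n\ge2\log\Lambda$ and put $Y=e^{3n/2}y_j$. The weight in \eqref{logweight} equals $1$ on $(y_j/\Lambda,\Lambda y_j)$, and $T=1-o(1)$ on its support.

Take a window of length $Y^{1-\sigma}$ with two seams. Apply \eqref{square}, with $\ell=1$, to $g=\sqrt\theta\,q\xi$. By Lemma~\ref{slice}, the terms containing derivatives of $\sqrt\theta$ are negligible. By \eqref{mass} and \eqref{log}, $\int q^2y^{-1}\av{\xi_x^2}=m\int q^2y^{-1}+o(1)$. Therefore
\[
\int\av{(q\xi)_y^2+q^2\xi_{xx}^2}=2m\int\frac{q^2}y+\int\av{(q\mathcal D\xi+q'\xi)^2}+o(1).
\]
We subtract this from \eqref{logweight}; the main terms cancel. Since $\HH^*\le C$ and $\int q'^2\av{\xi^2}\le C/n$, we get
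\[
\int q^2\big\langle(\mathcal D\xi)^2+|S|^2+\xi_{xy}^2+\xi_{yy}^2\big\rangle\le\frac Cn+o(1).
\]

Such windows have length $o(y_j)$. They cover $I_j$ with bounded overlap, except for parts within $2Y^{1-\sigma}$ of the free edges. By Theorem~\ref{t1}, the two edge strips contribute $O(Y^{1-\sigma})=o(|I_j|)$. So the upper limit of the quantity in the lemma is at most $C/n$, and $n$ is arbitrary.
\end{proof}

This proves part (c).

\subsection{The proof of Theorem~\ref{t2}}

Fix $\varphi\in C_c^\infty(0,1)$ with $\|\varphi\|_2=1$, and let $\varphi_j$ be its copy on $I_j$. Define
\[
g_j(z,s)=|I_j|^{-1/2}y_j^{-1/4}\,(\varphi_j\xi)(\sqrt{y_j}\,z,\ y_js),\qquad z\in\mathbb R .
\]
Let $\|\cdot\|$ be the norm of $L^2(dz)$. On each compact interval of $s>0$, for large $j$,
\begin{equation}\label{three}
\|g_j(s)\|^2\le Cs,\qquad\mathcal Dg_j\to0\ \text{ in }L^2,\qquad\|\partial_zg_j(s)\|^2\to m\ \text{ in }L^1(ds).
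\end{equation}
Here $C$ does not depend on the interval. The first statement follows from Theorem~\ref{t1}, and the second from Lemma~\ref{heat}. For the third, multiply
\[
\xi_x^2=m+2S_{11}-2\Gamma_x+2F_{xx}
\]
by $\varphi_j^2$ and integrate by parts. In the second and third statements, all terms with derivatives of $\varphi_j$ tend to zero by Lemma~\ref{slice} and \eqref{log}.

Fix $s_0\in(0,\min\{\eps,1/2\})$. Let $\tilde g_j$ solve $\mathcal D\tilde g_j=0$ for $s>s_0$, with $\tilde g_j(s_0)=g_j(s_0)$. Its Fourier transform in $z$ is
\[
\frac s{s_0}\,e^{-k^2(s-s_0)}\,\hat g_j(k,s_0).
\]
By the energy estimate for the heat equation, $g_j-\tilde g_j\to0$ in $H^1_sL^2_z\cap L^2_sH^2_z$ on bounded intervals. In particular it tends to zero in $L^2_z$ uniformly in $s$.

The measures $|\hat g_j(k,s_0)|^2dk$ are even and have bounded mass. Along a subsequence, $s_0^{-2}e^{2k^2s_0}|\hat g_j(k,s_0)|^2dk$ converges vaguely to an even measure $\mu$. For $s>s_0$ the Gaussian factor allows us to pass to the limit in \eqref{three}:
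\[
s^2\int k^2e^{-2k^2s}\,d\mu=m,\qquad s^2\int e^{-2k^2s}\,d\mu\le Cs\qquad\text{for all }s>s_0 .
\]
Letting $s\to\infty$ in the inequality gives $\mu(\{0\})=0$. The equality prescribes the Laplace transform of $k^2\mu$ in the variable $k^2$. Since $\int_{\mathbb R}|k|^3e^{-2k^2s}dk=1/(4s^2)$, uniqueness of the Laplace transform gives
\[
d\mu=4m|k|\,dk .
\]

It follows that, uniformly for $\eps\le s'\le1$ and $|r|\le1/\eps$,
\[
\int g_j(z,1)\,g_j(z+r,s')\,dz\longrightarrow4ms'\int_{\mathbb R}|k|e^{-k^2(1+s')}\cos(kr)\,dk
=\frac{4ms'}{1+s'}\,\mathcal K\Big(\frac r{\sqrt{1+s'}}\Big).
\]
Similarly,
\begin{align*}
\int_{1/2}^1\|\partial_sg_j\|^2ds&\longrightarrow\int_{1/2}^1\int(1-k^2s)^2e^{-2k^2s}\,d\mu\,ds=m\log2,\\
\int_{1/2}^1\|\partial_z^2g_j\|^2ds&\longrightarrow\int_{1/2}^1\int s^2k^4e^{-2k^2s}\,d\mu\,ds=m\log2 .
\end{align*}
These limits do not depend on the subsequence. By Lemma~\ref{heat}, the other parts of $\ee$ contribute nothing in the limit.

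We have proved (a) and (b) with the smooth weight $\varphi_j^2$ in place of the indicator of $I_j$. (A shift by $O(\sqrt{y_j})$ changes $\varphi_j$ by $o(1)$.) Now let $\varphi$ tend boundedly to the indicator of $(0,1)$, uniformly on compact subsets. By Theorem~\ref{t1}, end pieces of $I_j$ of relative length $\delta$ contribute $O(\delta)$. Undoing the rescaling, with $m=2\Delta/T_0$, completes the proof. \qed

\end{document}
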